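\documentclass{article}

\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathrsfs}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\D{\mathscr D}
\def\DD{\mathbb D}
\def\HH{\mathcal H}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\X{\mathbb X}
\def\Z{\mathbb Z}
\def\e{\mathrm e}
\def\d{\mathrm d}
\def\Const{{\rm Const.}\,}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Absolutely continuous spectrum imposes no rate of escape\\
in dimension two or more}
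\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $d\ge2$ we construct Schr\"odinger operators with small bounded
potentials and an absolutely continuous band in which the mean square displacement
grows as slowly as one wishes along a sequence of times. The time average in the
Guarneri-Combes-Last bound thus cannot be removed, and we show that its exponent $1/d$
is attained. On the lattice, the proofs rest on a local inverse spectral theorem for
discrete Schr\"odinger operators.
\end{abstract}

\section{Introduction}\label{Intro}

Little can be said about the motion of a quantum particle from the spectral type of its
Hamiltonian alone. Let $H=-\Delta+V$ act in $\ell^2(\Z^d)$ or $L^2(\R^d)$ with $V$
bounded, let $X$ be the position operator, and set
$$
M_p(\psi,t):=\big\||X|^{p/2}\e^{-itH}\psi\big\|^2,\qquad p>0.
$$
For a vector $\psi\ne0$ in the absolutely continuous subspace, there are two general
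results. The RAGE theorem gives $M_p(\psi,t)\to\infty$, without a rate. The theorem of
Guarneri, Combes and Last \cite{Com93,Gua89,Las96} gives a rate after averaging: for
some $c>0$ and all large $T$,
\begin{equation}\label{GCL}
\frac1T\int_0^T\d t\,M_p(\psi,t)\ge c\,T^{p/d}.
\end{equation}
Behind \eqref{GCL} lies an estimate on sojourn times: a state with bounded energy and
bounded spectral density spends a total time $O(r^d)$ in a ball of radius $r$.

Two questions arise at once. Can the time average be dropped? Is $1/d$ the right
exponent for Schr\"odinger operators with bounded potentials? Lower bounds without
averaging are known for periodic potentials and for classes of almost periodic or
decaying ones (see \cite{AK98,DZ25,GK20,KLSS15,KPS21} and references therein). The lack
of a general bound of this kind is pointed out in \cite{GK20}, and the passage from
averaged to unaveraged bounds is among the open questions of \cite[Sec.~3]{DMY24}. The
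one-dimensional case is the subject of the recent preprint \cite{PB26}. On the second
question, the closest works are those of Kiselev and Last \cite{KL00}, who discuss
diffusive motion in a spiral domain of the plane, and of Bellissard and Schulz-Baldes
\cite{BS00}, who come close to the exponent $1/3$ in dimension three with sums of Jacobi
matrices. We know of no bounded potential on the whole space, $d\ge2$, for which the
exponent $1/d$ was shown to be attained, or the unaveraged bound to fail.

In this paper we answer both questions for every $d\ge2$, on $\Z^d$ and on $\R^d$. Our
main result is Theorem \ref{main}. Given any function $g$ tending to infinity, it
provides an arbitrarily small potential whose lowest band is purely absolutely
continuous, and times $t_k\to\infty$, such that
$$
M_2(\psi,t_k)=o\big(g(t_k)\big)
$$
for all rapidly decaying states $\psi$ of that band. So, at individual times, the
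conclusion of the RAGE theorem on $M_2$ cannot be improved. Theorem \ref{sharp} provides
another potential for which $M_p(\psi,t)\le t^{p/d+o(1)}$ for all $p$. On $\R^d$, the
entire spectrum of both operators is absolutely continuous.

Our approach is related to the idea on which Richard and Tiedra de Aldecoa base their theory
of time delay \cite{RTa,RTb}: localisation in space is governed by the time operator
$i\frac\d{\d\lambda}$, so that a question about position becomes a question about the
oscillation of functions of the energy. The
hypotheses of \cite{RTa,RTb} do not hold here, and Lemma \ref{clock} is a loose, one-sided
analogue of their formula. The function $\e^{-it\lambda}$ is the eigenfunction of the
time operator with eigenvalue $t$, and it displaces a state by at most $\Const|t|$. But
if the spectrum is concentrated near an arithmetic progression of step $2\pi/P$, this
eigenvalue is in effect defined only modulo $P$, and the position behaves like the hand
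of a clock. We attach one such clock to each coordinate. For Theorem \ref{sharp}, the
coordinates share out the digits of $t$. For Theorem \ref{main}, they have slightly
different periods $P+D,\ldots,P+dD$. Together they then determine $t$ over a very long
interval, which leads to absolute continuity, and yet at time $P$ every hand is within
$\Const D$ of its starting point. The use of sums of one-dimensional operators with
singular spectra is taken from \cite{BS00,Sim96}.

This plan requires one-dimensional operators with a prescribed spectral measure in an
energy interval. On $\R$, they come from a theorem of Marchenko \cite{Mar91}. On $\Z$,
classical inverse theory yields Jacobi matrices, whose off-diagonal entries are not
under control. We show in Theorem \ref{inverse} that on a suitable interval every
measure with infinite support is, up to a constant factor, the spectral measure of a
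discrete Schr\"odinger operator with a small potential. We have not found this result in
the literature, and it may be of use elsewhere.

Let us also state what is not claimed. The potentials are not asserted to be ergodic.
The initial states belong to the lowest band; they can be taken exponentially decaying,
but we do not treat compactly supported ones. On $\Z^d$ we do not determine the spectral
type above that band. Finally, Theorem \ref{main} covers the moments of order
$p\le2d-2$ only.

\section{Operators $\boldsymbol h$ and $\boldsymbol Q$}\label{SecClock}

Let $\X$ be $\Z$ or $\R$, and let $Q$ be the position operator in $L^2(\X)$. We consider
$h=-\Delta+v$ with $v$ real and bounded, where $(-\Delta u)(n)=2u(n)-u(n+1)-u(n-1)$ on
$\Z$. We write $E^h$ for the spectral measure of $h$ and
$\langle x\rangle:=(1+|x|^2)^{1/2}$.

For a bounded operator $B$ and $\alpha\ge0$, we set
$$
\|B\|_\alpha:=\sup\big|\big\langle\e^{\bar zQ}\varphi,B\e^{-zQ}\psi\big\rangle\big|,
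$$
where $|\re z|\le\alpha$ and $\varphi,\psi$ are compactly supported unit vectors. When
finite, this is the supremum of the norms of the operators $\e^{zQ}B\e^{-zQ}$, and so it
is submultiplicative. The three lines theorem gives
\begin{equation}\label{lines}
\|B\|_{\vartheta\alpha}\le\|B\|^{1-\vartheta}\|B\|_\alpha^\vartheta,
\qquad0\le\vartheta\le1.
\end{equation}
Cauchy's inequalities give $\|\ad_Q^k(B)\|\le k!\,\alpha^{-k}\|B\|_\alpha$ for the
iterated commutators. Since $Q^sB=\sum_k\binom sk\ad_Q^k(B)Q^{s-k}$, it follows that
\begin{equation}\label{weights}
\big\|\langle Q\rangle^sB\langle Q\rangle^{-s}\big\|\le C_s\,\alpha^{-s}\|B\|_\alpha,
\qquad s\in\N,\quad0<\alpha\le1.
\end{equation}

Our only assumption describes the bottom of the spectrum of $h$. It involves a number
$\lambda_0<0$, a compact interval $I\subset(-\infty,\lambda_0/2)$ of length $|I|>0$
centred at $\lambda_0$, and a probability measure $\nu$ on $[0,1]$.

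\begin{Assumption}\label{model}
The part of $h$ in $(-\infty,\lambda_0/2)$ is unitarily equivalent to multiplication by
$\min I+|I|x$ in $L^2([0,1],\d\nu(x))$.
\end{Assumption}

Under this assumption we set
$$
\gamma:=2\pi/|I|,\qquad h_I:=\gamma(h-\min I)E^h(I),\qquad U(t):=\e^{-ith_I}.
$$
On the range of $E^h(I)$, the operator $U(t)$ equals $\e^{-i\gamma th}$ up to a phase.
On the orthogonal complement it is the identity. Therefore
\begin{equation}\label{delta}
\|U(t)-1\|\le2\pi\delta(t),\qquad\delta(t):=\sup_{x\in\supp\nu}\dist(tx,\Z).
\end{equation}
The distance over which $U(t)$ moves a state is measured by
$$
R(t):=\min\big\{L\ge1\mid\|U(t)\|_{1/L}\le\e\big\}.
$$

\begin{Lemma}\label{clock}
Let $h$ satisfy Assumption \ref{model}. Then:
\begin{enumerate}
\item[(a)] $R(t)\le\Const(1+|t|)$ and $R(t+t')\le R(t)+R(t')$.
\item[(b)] If $k\ge1$ and $\delta(t)\le2^{-k}$, then $R(mt)\le4\pi kR(t)$ for all
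integers $0\le m\le2^k$.
\item[(c)] If $s\in\N$, $t\ge1$, $\Lambda\ge1$ and $\delta(t)\le\Lambda t^{-s}$, then
$\|\langle Q\rangle^sU(t)\langle Q\rangle^{-s}\|\le\Const\Lambda$, with a constant
depending only on $h$, $I$ and $s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The operator $h_I$ is an integral of the resolvent along a contour which surrounds
$I$ and avoids $\sigma(h)$. By the Combes-Thomas estimate \cite{CT73}, there is
$\alpha_0\in(0,1]$ with $c:=\|h_I\|_{\alpha_0}<\infty$. So
$\|U(t)\|_{\alpha_0}\le\e^{c|t|}$, and \eqref{lines} with $\vartheta=(1+c|t|)^{-1}$
gives the first claim. For $L=R(t)+R(t')$, \eqref{lines} gives
$\|U(t)\|_{1/L}\|U(t')\|_{1/L}\le\e^{R(t)/L}\e^{R(t')/L}=\e$, whence the second.

(b) Let $B:=U(t)-1$ and $\alpha:=1/R(t)$. We have $\|B\|\le2\pi2^{-k}$ and
$\|B\|_\alpha\le\e+1\le2\pi$. So $\|B\|_{\alpha/k}\le4\pi2^{-k}$ by \eqref{lines}, and
$\|U(mt)\|_{\alpha/k}\le(1+4\pi2^{-k})^m\le\e^{4\pi}$. It remains to apply \eqref{lines}
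with $\vartheta=1/(4\pi)$.

(c) With the same $B$, we obtain from \eqref{lines} and \eqref{delta}
$$
\|B\|_{\alpha_0/t}\le(2\pi\Lambda t^{-s})^{1-1/t}(2\e^{ct})^{1/t}
\le\Const\Lambda t^{-s},
$$
because $t^{1/t}\le2$. The claim follows from \eqref{weights}.
\end{proof}

\section{Inverse problem for $\boldsymbol h$}\label{SecInverse}

We show here that Assumption \ref{model} can be met for any $\nu$ with infinite support.
Most of the section concerns $\X=\Z$. The potential will be a sequence of distant wells,
as in \cite{Kla83}. To a first approximation, such wells behave like the sites of a
Jacobi matrix, whose entries are fixed by their depths and their distances. We make this
picture exact by a fixed point argument, and for that purpose the wells must be allowed
to move continuously along the lattice.

Fix $\varepsilon>0$, and then $\kappa_0>0$ with
$2\sinh(2\kappa_0)\le\min\{\varepsilon,1\}$. We write
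$\lambda(\zeta):=2-2\cosh\zeta$ and $\lambda_0:=\lambda(\kappa_0)$. For $x\in\R$ and
$0<\kappa\le2\kappa_0$, let
$$
W_{x,\kappa}(n):=\max\big\{\e^\kappa-\e^{\kappa(2|n-x|-1)},0\big\},\qquad n\in\Z.
$$
This function is supported in $\{|n-x|<1\}$, is bounded by $\min\{\varepsilon,1\}$, and
depends continuously on $(x,\kappa)$. Substitution shows that $\e^{-\kappa|n-x|}$ is an
eigenfunction of $-\Delta-W_{x,\kappa}$ with eigenvalue $\lambda(\kappa)$. On the
hyperplane $u(\lfloor x\rfloor)=0$ one has
$\langle u,-\Delta u\rangle\ge|u(\lfloor x\rfloor+1)|^2\ge\langle u,W_{x,\kappa}u\rangle$.
Hence
\begin{equation}\label{onewell}
\sigma(-\Delta-W_{x,\kappa})=\{\lambda(\kappa)\}\cup[0,4].
\end{equation}

For $\zeta\in\C$ near $\kappa_0$, a solution of
$(-\Delta-W_{x,\kappa})u=\lambda(\zeta)u$ has the form
$\alpha\e^{-\zeta(n-x)}+\beta\e^{\zeta(n-x)}$ for $n\le x$, and the same form with
coefficients $\alpha',\beta'$ for $n\ge x$. We define the matrix
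$\mathsf M=\mathsf M(x,\kappa;\zeta)$ by
$\binom\alpha\beta=\mathsf M\binom{\alpha'}{\beta'}$. It is jointly continuous,
$1$-periodic in $x$, holomorphic in $\zeta$ and real for real $\zeta$. Constancy of the
Wronskian gives $\det\mathsf M=1$. Let $a:=\mathsf M_{11}$ and $b:=\mathsf M_{12}$. At
$\zeta=\kappa$, the eigenfunction shows that $\mathsf M\binom10=\binom01$. So
\begin{equation}\label{wigner}
a(\kappa)=0,\qquad b(\kappa)=-1,\qquad\hbox{and moreover}\qquad
a'(\kappa)=N:=\sum_{n\in\Z}\e^{-2\kappa|n-x|}.
\end{equation}
To see the last equality, let $u_\zeta$ be the solution with $(\alpha',\beta')=(1,0)$.
Differentiate Green's identity
$$
(2\cosh\zeta-2\cosh\kappa)\sum_{n>k}u_\zeta(n)u_\kappa(n)
=u_\zeta(k)u_\kappa(k+1)-u_\zeta(k+1)u_\kappa(k)
$$
at $\zeta=\kappa$ and let $k\to-\infty$. The two sides tend to $2N\sinh\kappa$ and
$2a'(\kappa)\sinh\kappa$. This is the counterpart, for a bound state, of the
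Eisenbud-Wigner identity between an energy derivative and a sojourn time.

We set $A:=-ab$ and $c:=\mathsf M_{22}/b$. Since $\det\mathsf M=1$, one has for
$m\ne0$ and $\rho\in\C$
\begin{equation}\label{moebius}
\frac1m=A-b^2\rho\quad\Longrightarrow\quad
\mathsf M\binom1\rho=-\frac1{bm}\binom1{m+c}.
\end{equation}
By \eqref{wigner} and periodicity in $x$, there are $r_0\in(0,\kappa_0/2)$ and $K\ge1$
with the following property. For $x\in\R$, $|\kappa-\kappa_0|\le r_0$ and
$|\zeta-\kappa_0|\le r_0$, the functions
\begin{equation}\label{K}
b,\quad\frac1b,\quad c,\quad N,\quad\frac1N,\quad\frac1A-\frac1{N(\zeta-\kappa)}
\end{equation}
are holomorphic in $\zeta$ and bounded by $K$. We fix $r:=\min\{r_0,1/(100K^2)\}$, write
$\xi:=\zeta-\kappa_0$, and put
$$
\DD:=\{|\xi|<r\},\qquad\A:=\{r/2<|\xi|<r\},\qquad J:=[\kappa_0-\eta,\kappa_0+\eta],
$$
where $0<\eta\le r/4$. Only $\eta$ remains to be chosen. In this section, $O(\eta)$ and
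$o(1)$ refer to $\eta\to0$ and are uniform in all other variables.

A function $f$ holomorphic in $\A$ has a Laurent expansion $\sum_k[f]_k\xi^k$. Its
regular part $f_+$ and its principal part $f_-$ collect the terms with $k\ge0$ and
$k<0$. Cauchy's inequalities give $|f_-|\le2\sup_\A|f|$ for $|\xi|\ge3r/4$, and so the
maximum principle gives
\begin{equation}\label{regular}
\sup_\DD|f_+|\le3\sup_\A|f|.
\end{equation}
Let $\mathcal G$ be the set of functions holomorphic in $\DD$, real on $\DD\cap\R$ and
bounded by $2K$. It is convex, and compact for locally uniform convergence. We call a
function \emph{admissible} if it has the form
$$
m=C_\mu+g,\qquad C_\mu(\zeta):=\int\frac{\d\mu(s)}{\zeta-s},
$$
where $g\in\mathcal G$ and $\mu$ is a positive measure on $J$ with infinite support and
mass $\theta\in[\frac1{2K},2K]$. Note that $|\xi g|\le\theta/25$ in $\DD$.

\begin{Lemma}\label{step}
If $m$ is admissible, then $m$ has no zero in $\DD\setminus J$, and $(1/m)_-=-C_\tau$
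for a positive measure $\tau$ on $J$ with infinite support and mass $O(\eta)$. The map
$(\mu,g)\mapsto\tau$ is continuous, measures being given the weak topology.
\end{Lemma}

\begin{proof}
Since $\re(1-u)^{-1}>1/2$ for $|u|<1$, one has $\re(\xi m)\ge\theta/2-\theta/25$ for
$\eta<|\xi|<r$. For $|\xi|<r/2$ one has $|g'|\le4K/r$. If in addition $\im\xi>0$, then
$$
\im m\le\big(-\theta r^{-2}+4Kr^{-1}\big)\im\xi<0.
$$
By symmetry, $f:=1/m$ is thus holomorphic in $\DD\setminus J$. The formula $f_-=f-f_+$
extends $f_-$ to $\C\setminus J$. This extension is real on $\R\setminus J$ and vanishes
at infinity, and near $J$ it satisfies $\im f_-\ge-\im f_+$ in the upper half-plane. By
the minimum principle, $\im f_-\ge0$ in the whole upper half-plane. The Herglotz
representation then gives $f_-=-C_\tau$ with $\tau\ge0$ supported in $J$.

If $\tau$ had finite support, then $f$ and $m$ would be meromorphic in $\DD$, and $\mu$
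would have finite support. On $\A$ one has $f=\xi/(\theta+\xi g)+O(\eta)$, and the first
term is holomorphic in $\DD$. So $\tau(J)=-[f]_{-1}=O(\eta)$. Finally, the moments of
$\tau$ about $\kappa_0$ are, up to sign, Laurent coefficients of $f$, and these are
continuous in $(\mu,g)$.
\end{proof}

Given sequences $(x_n)$ and $(\kappa_n)$, we write $\ell_n:=x_{n+1}-x_n$, and we denote
by $A_n,b_n,c_n,N_n$ the quantities attached to $W_{x_n,\kappa_n}$.

\begin{Proposition}\label{fixed}
Let $\eta$ be small enough. For every probability measure $\mu$ on $J$ with infinite
support, there exist $0=x_1<x_2<\cdots$, numbers $\kappa_n$ with
$|\kappa_n-\kappa_0|\le r/4$, and admissible functions $m_n=C_{\mu_n}+g_n$, such that
$\mu_1$ is a multiple of $\mu$ and
\begin{equation}\label{fraction}
\frac1{m_n}=A_n-b_n^2\,\e^{-2\zeta\ell_n}(m_{n+1}+c_{n+1})\quad\hbox{on }\A,\qquad n\ge1.
\end{equation}
Moreover $\ell_n\ge\ell_*$, where $\ell_*$ is independent of $n$ and $\mu$ and tends to
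infinity as $\eta\to0$.
\end{Proposition}

\begin{proof}
(i) Let $\mathcal K$ be the set of sequences $(g_n,\theta_n,\kappa_n)_{n\ge1}$ with
$g_n\in\mathcal G$, $\theta_n\in[\frac1{2K},2K]$ and $|\kappa_n-\kappa_0|\le r/4$. With
the product topology, it is a compact convex subset of a Fr\'echet space.

To an element of $\mathcal K$ we associate positions and measures by induction, starting
from $x_1:=0$ and $\mu_1:=\theta_1\mu$. Suppose that $x_n$ is known, and that $\mu_n$
has mass $\theta_n$ and infinite support. Set $m_n:=C_{\mu_n}+g_n$, and let $\tau_n$ be
given by Lemma \ref{step}. There is a unique $\ell_n\in\R$ for which the measure
\begin{equation}\label{next}
\d\mu_{n+1}(s):=b_n(s)^{-2}\e^{2s\ell_n}\d\tau_n(s)
\end{equation}
has mass $\theta_{n+1}$, since this mass increases strictly from $0$ to $\infty$ with
$\ell_n$. We set $x_{n+1}:=x_n+\ell_n$. By induction, $x_n$ and $\mu_n$ are continuous
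functions on $\mathcal K$. The inequality
$\frac1{2K}\le K^2\tau_n(J)\max\{1,\e^{4\kappa_0\ell_n}\}$ and the bound
$\tau_n(J)=O(\eta)$ give $\ell_n\ge\ell_*\to\infty$.

(ii) Let $1/\widetilde m_n$ be the right-hand side of \eqref{fraction}. The functions
$1/A_n$, $b_n$, $c_{n+1}$ and $m_{n+1}$ are uniformly bounded on $\A$, where
$\re\zeta\ge\kappa_0/2$. So, for small $\eta$, the function $\widetilde m_n$ is
holomorphic in $\A$ and
\begin{equation}\label{close}
\widetilde m_n=1/A_n+o(1)\quad\hbox{on }\A.
\end{equation}
We define a new sequence by
$$
\widetilde g_n:=(\widetilde m_n)_+,\qquad
\widetilde\theta_n:=[\widetilde m_n]_{-1},\qquad
\widetilde\kappa_n:=\kappa_n+\frac{[m_n]_{-2}}{\theta_n}
-\frac{[\widetilde m_n]_{-2}}{\widetilde\theta_n}.
$$
All Laurent coefficients are real, and the principal part of $1/A_n$ is
$1/(N_n(\zeta-\kappa_n))$. Hence \eqref{K}, \eqref{regular} and \eqref{close} give
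$$
|\widetilde g_n|\le K+o(1),\qquad\widetilde\theta_n=\frac1{N_n}+o(1),\qquad
[\widetilde m_n]_{-2}=\frac{\kappa_n-\kappa_0}{N_n}+o(1).
$$
As $|[m_n]_{-2}|\le\eta\theta_n$, it also follows that
$\widetilde\kappa_n=\kappa_0+o(1)$. For small $\eta$ we have therefore defined a map from
$\mathcal K$ to itself. It is continuous, because Laurent coefficients are integrals over
the circle $|\xi|=3r/4$, and convergence in $\mathcal G$ is equivalent to convergence of
each coefficient. By the Schauder-Tychonoff theorem, it has a fixed point.

(iii) We show that $m_n=\widetilde m_n$ at a fixed point. By \eqref{next}, the principal
part of $b_n^2\e^{-2\zeta\ell_n}C_{\mu_{n+1}}$ is $C_{\tau_n}$. So $1/\widetilde m_n$ and
$1/m_n$ have the same principal part, and $F:=1/\widetilde m_n-1/m_n$ contains only
non-negative powers of $\xi$. The fixed point equations say that
$[m_n]_k=[\widetilde m_n]_k$ for $k\ge-2$. So
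$\xi^2m_n\widetilde m_nF=\xi^2(m_n-\widetilde m_n)$ contains only negative powers. By
orthogonality,
$$
\int_{|\xi|=3r/4}|\d\xi|\,(\xi m_n)(\xi\widetilde m_n)|F|^2=0.
$$
On this circle, \eqref{K} and \eqref{close} imply
$$
|\xi m_n/\theta_n-1|\le\tfrac1{25}+o(1),\qquad
|N_n\xi\widetilde m_n-1|\le\tfrac12+\tfrac1{100}+o(1).
$$
For small $\eta$, both $\xi m_n$ and $\xi\widetilde m_n$ thus have arguments in
$(-\pi/4,\pi/4)$. Their product has positive real part, and so $F=0$.
\end{proof}

We can now solve the inverse problem, on the lattice and on the line.

\begin{Theorem}\label{inverse}
Let $\X=\Z$ or $\R$, and let $\varepsilon>0$. There exists $\lambda_0<0$ with the
following property. If $I$ is a short enough compact interval centred at $\lambda_0$,
then for every probability measure $\nu$ on $[0,1]$ with infinite support there is a
potential $v:\X\to[-\varepsilon,0]$ for which Assumption \ref{model} holds. Furthermore:
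\begin{enumerate}
\item[(a)] If $\X=\Z$, the spectral measure of $\delta_0$ in $(-\infty,\lambda_0/2)$ is a
positive multiple of the image $\nu_I$ of $\nu$ under $x\mapsto\min I+|I|x$.
\item[(b)] If $\X=\R$, then $v$ is real analytic, and the part of $h$ in
$[\lambda_0/2,\infty)$ is purely absolutely continuous.
\end{enumerate}
\end{Theorem}

\begin{proof}
Points (i)--(iii) treat $\X=\Z$. We take $\eta$ small, $I\subset\lambda(J)$, and the
measure $\mu$ on $J$ whose image under $\lambda(\cdot)$ is $\nu_I$. With the sequences of
Proposition \ref{fixed}, we set $v:=-\sum_nW_{x_n,\kappa_n}$. The wells are disjoint, so
$-\varepsilon\le v\le0$.

(i) We first compute the Green function. Let $\zeta\in\A$ and $\rho_n:=m_n+c_n$. Let $u$
be the solution of $hu=\lambda(\zeta)u$ with coefficients $(1,\rho_1)$ to the left of the
first well. By \eqref{moebius} and \eqref{fraction}, its coefficients to the left and to
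the right of the $n$-th well are
$$
\alpha_n(1,\rho_n)\quad\hbox{and}\quad
-b_nm_n\alpha_n\big(1,\e^{-2\zeta\ell_n}\rho_{n+1}\big),\qquad\hbox{where}\quad
\alpha_{n+1}=-b_nm_n\e^{-\zeta\ell_n}\alpha_n.
$$
For small $\eta$ it follows that $|\alpha_{n+1}|\le|\alpha_n|/2$, and that
$|u(k)|\le\Const|\alpha_n|\e^{-\kappa_0(k-x_n)/2}$ for $x_n\le k\le x_{n+1}$. So $u$ is
square summable at $+\infty$. The solution which is square summable at $-\infty$ equals
$\e^{\zeta k}$ for $k\le0$. Hence
$$
\big\langle\delta_0,(h-\lambda(\zeta))^{-1}\delta_0\big\rangle
=\frac{1+\rho_1}{2\sinh\zeta}=\frac{\theta_1C_\mu+g_1+c_1+1}{2\sinh\zeta}
$$
for non-real $\zeta\in\A$, and then for non-real $\zeta\in\DD$ by analytic continuation.
The difference between $1/(2(\zeta-s)\sinh\zeta)$ and $1/(\lambda(s)-\lambda(\zeta))$ is
holomorphic in $\DD$. By Stieltjes inversion, the spectral measure of $\delta_0$ in
$\lambda(\DD\cap\R)$ is $\theta_1\nu_I$.

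(ii) Next, let $E<\lambda_0/2$ lie outside $\lambda(\DD\cap\R)$. Its distance to the
spectra \eqref{onewell} of the individual wells is at least some $\omega>0$ independent
of $E$ and $\eta$. Take a partition of unity $\sum_j\chi_j^2=1$ on $\Z$, with supports of
diameter at most $\ell_*/2$, such that
$\sum_j\|[\Delta,\chi_j]\varphi\|^2\le\Const\ell_*^{-2}\|\varphi\|^2$. Each support meets
at most one well. So, for all $\varphi\in\ell^2(\Z)$,
$$
\omega\|\varphi\|\le\Big(\sum_j\|(h-E)\chi_j\varphi\|^2\Big)^{1/2}
\le\|(h-E)\varphi\|+\Const\ell_*^{-1}\|\varphi\|.
$$
Thus $E\notin\sigma(h)$ if $\eta$ is small. Together with (i), this proves (a).

(iii) It remains to show that $e_0$ is cyclic for the part of $h$ in
$(-\infty,\lambda_0/2)$, where $e_k:=E^h((-\infty,\lambda_0/2))\delta_k$. Write this part
as $\lambda(Z)$, with $Z$ bounded and bounded below by a positive constant. For $k\le-1$
one has $e_{k+1}+e_{k-1}=2\cosh(Z)e_k$. So the bounded sequence
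$f_k:=e_{k-1}-\e^{-Z}e_k$ satisfies $f_{k+1}=\e^{-Z}f_k$ for $k\le-1$, which forces
$f_0=0$. Thus $e_{-1}=\e^{-Z}e_0$. Since the pair $\delta_{-1},\delta_0$ is cyclic for
$h$, Assumption \ref{model} follows.

(iv) For $\X=\R$ we use Marchenko's theorem \cite{Mar91} (see also \cite{Kot08}), which
reads as follows. Let $L>0$, and let $\varsigma$ be a positive measure on $(-L,L)$ with
$\int(L^2-s^2)^{-1}\d\varsigma(s)\le1$. Then there is a real analytic potential
$v:\R\to[-2L^2,0]$ whose Weyl functions $m_\pm=\pm u_\pm'(0)/u_\pm(0)$ at non-real
$z=-k^2$, $\re k>0$, are
$$
m_\pm=-k+\int\frac{\d\varsigma(s)}{k\mp s}.
$$

Take $2L^2=\varepsilon$, $\lambda_0=-L^2/2$ and $I\subset(-L^2,\lambda_0/2)$, and set
$\Phi(z):=1+\theta\int(E-z)^{-1}\d\nu_I(E)$. For small $\theta>0$, the Herglotz function
$-1/\Phi$ is holomorphic outside a compact subset of $(-L^2,0)$. So
$1/\Phi(-k^2)=1-\int(k^2-s^2)^{-1}\d\varsigma(s)$ for a positive measure $\varsigma$
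compactly supported in $(0,L)$. Marchenko's condition holds because $\Phi(-L^2)>0$. For
the resulting potential, $G:=-1/(m_++m_-)=\Phi/(2k)$, and the Weyl matrix of $h$ is
$$
G\begin{pmatrix}1&-m_-\\-m_-&m_-^2\end{pmatrix}
+\begin{pmatrix}0&-1/2\\-1/2&m_-\end{pmatrix}.
$$
On $(-\infty,0)$ the function $m_-$ is real and holomorphic. So the spectral matrix
measure there has rank one and is equivalent to $\nu_I$, which gives Assumption
\ref{model}. On $(0,\infty)$ the Weyl matrix has continuous boundary values, and near $0$
it is $O(|z|^{-1/2})$. This proves (b).
\end{proof}

\section{Time-averaged transport}\label{SecAverage}

From now on $d\ge2$, and $H=-\Delta+V$ acts in $\HH=L^2(\X^d)$. The two operators that we
construct have the following spectral properties in common.

\begin{Definition}\label{band}
The operator $H$ has an absolutely continuous lowest band if there is a real
$E_*\notin\sigma(H)$ such that $\HH_0:=E^H((-\infty,E_*))\HH$ is non-zero and contained
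in $\HH_{\rm ac}(H)$. We then set
$$
\D:=\big\{\psi\in\HH_0\mid\langle X\rangle^s\psi\in\HH\hbox{ for all }s\in\N\big\}.
$$
\end{Definition}

By the Combes-Thomas estimate, the projection onto $\HH_0$ of a compactly supported
vector decays exponentially. So $\D$ is dense in $\HH_0$.

Fix $\varepsilon>0$, and take $\lambda_0$ and $I$ from Theorem \ref{inverse} applied with
$\varepsilon/d$, with $d|I|<|\lambda_0|/2$. This fixes $\gamma=2\pi/|I|$ before any
measure is chosen. Given probability measures $\nu_1,\ldots,\nu_d$ on $[0,1]$ with
infinite supports, we denote by $v_j,h_j,U_j,R_j,\delta_j$ the objects attached to
$\nu_j$, and we set
\begin{equation}\label{V}
V(x):=v_1(x_1)+\cdots+v_d(x_d)\in[-\varepsilon,0].
\end{equation}

\begin{Proposition}\label{sum}
Suppose that $\nu_1*\cdots*\nu_d$ is absolutely continuous. Then $H$ has an absolutely
continuous lowest band, on which it is unitarily equivalent to multiplication by
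$d\min I+|I|\sum_jx_j$ in $L^2(\nu_1\otimes\cdots\otimes\nu_d)$. If $\X=\R$, then $H$ is
purely absolutely continuous. For $\psi\in\D$, $s\in\N$ and $t\in\R$,
\begin{equation}\label{moments}
M_{2s}(\psi,\gamma t)\le\Const\max_j
\big\|\langle Q\rangle^sU_j(t)\langle Q\rangle^{-s}\big\|^2\,
\big\|\langle X\rangle^s\psi\big\|^2.
\end{equation}
\end{Proposition}

\begin{proof}
The operator $H$ is the sum of the commuting operators $h_j$, each acting on one
variable, and $\sigma(h_j)\subset I\cup[\lambda_0/2,\infty)$. The condition on $|I|$
allows us to choose $E_*$ with $d\max I<E_*<(d-1)\min I+\lambda_0/2$. Then
$E_*\notin\sigma(H)$, and $\HH_0$ is the tensor product of the ranges of the
$E^{h_j}(I)$. This gives the unitary equivalence, and absolute continuity on $\HH_0$
follows from the hypothesis.

If $\X=\R$, then $\HH_0^\perp$ is a sum of tensor products, each of which has an
absolutely continuous factor by Theorem \ref{inverse}.(b). A convolution with one
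absolutely continuous factor is absolutely continuous, and so
$\HH_0^\perp\subset\HH_{\rm ac}(H)$.

Finally, $\e^{-i\gamma tH}$ equals $U_1(t)\otimes\cdots\otimes U_d(t)$ on $\HH_0$, up to
a phase. The factors other than $U_j(t)$ are unitary and commute with $X_j$. So
$\|X_j^s\e^{-i\gamma tH}\psi\|=\|X_j^sU_j(t)\psi\|$, and \eqref{moments} follows.
\end{proof}

The first application uses the classical factorisation of Lebesgue measure obtained by
splitting the digits of a real number.

\begin{Theorem}\label{sharp}
Let $\X=\Z$ or $\R$, $d\ge2$ and $\varepsilon>0$. There is a potential
$V:\X^d\to[-\varepsilon,0]$ such that $H$ has an absolutely continuous lowest band, which
is an interval of simple spectrum, and such that
$$
M_p(\psi,t)\le t^{p/d+o(1)},\qquad t\to\infty,
$$
for all $\psi\in\D$ and $p>0$. Consequently, for $\psi\ne0$,
$$
\lim_{T\to\infty}\frac1{p\log T}\log\Big(\frac1T\int_0^T\d t\,M_p(\psi,t)\Big)=\frac1d.
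$$
If $\X=\R$, then $V$ is real analytic and $H$ is purely absolutely continuous.
\end{Theorem}

\begin{proof}
Let $q_0:=1$ and $q_k:=2^kq_{k-1}$. Let $a_k$, $k\ge1$, be independent and uniformly
distributed in $\{0,\ldots,2^k-1\}$, and let $\nu_j$ be the law of $\sum a_k/q_k$, the
sum being over $k\equiv j\pmod d$. Almost every point of $[0,1]$ has a unique expansion
$\sum_{k\ge1}a_k/q_k$. So addition is an isomorphism, up to null sets, from
$\nu_1\otimes\cdots\otimes\nu_d$ to Lebesgue measure on $[0,1]$. The spectral claims
follow from Proposition \ref{sum}.

Fix $j$, and set $r_k:=\sup_{0\le t\le q_k}R_j(t)$. Lemma \ref{clock}.(a) gives
$r_0<\infty$ and $r_k\le2^kr_{k-1}$. If $k\not\equiv j$, the points of $\supp\nu_j$ have
an expansion whose $k$-th digit is zero, so that $\delta_j(q_{k-1})\le2^{-k}$. Writing
$t\le q_k$ as $mq_{k-1}+t'$ with $0\le m\le2^k$ and $0\le t'\le q_{k-1}$, we then get
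$r_k\le(1+4\pi k)r_{k-1}$ from Lemma \ref{clock}.(a)--(b). Therefore
$$
\log_2r_k\le\sum_{l\le k,\ l\equiv j}l+O(k\log k)=\frac{k^2}{2d}+O(k\log k).
$$
For $q_{k-1}\le t\le q_k$ one has $\log_2t=k^2/2+O(k)$, and so
$R_j(t)\le t^{1/d+o(1)}$. For even integers $p$, the bound on $M_p$ follows from
\eqref{weights} and \eqref{moments}. H\"older's inequality extends it to all $p>0$. The
value of the limit then follows from \eqref{GCL}.
\end{proof}

\begin{Remark}
By Chebyshev's inequality, each non-zero state of $\D$ has a sojourn time of at least
$r^{d-o(1)}$ in the ball of radius $r$. So the volume bound $O(r^d)$ recalled in the
Introduction is saturated as well, at the level of exponents.
\end{Remark}

\section{Transport at individual times}\label{SecMain}

We now look for measures whose convolution is absolutely continuous, although each of
them is concentrated near arithmetic progressions of almost the same step. They are built
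one factor at a time, in the manner of Riesz products. In the next lemma
$\T:=\R/\Z$, and the essential point is that $D$ and $\Lambda$ do not depend on $P$.

\begin{Lemma}\label{combs}
Let $f_1,\ldots,f_d$ be continuous probability densities on $\T$, and let $\beta>0$.
There exist integers $D,\Lambda\ge1$ such that, for every large enough integer $P$, there
are continuous probability densities $\widetilde f_1,\ldots,\widetilde f_d$ with
$$
\supp\widetilde f_j\subset\supp f_j\cap
\big\{x\mid\dist\big((P+jD)x,\Z\big)\le\Lambda P^{1-d}\big\}
$$
and
$\|\widetilde f_1*\cdots*\widetilde f_d-f_1*\cdots*f_d\|_{L^1}\le\beta$.
\end{Lemma}

\begin{proof}
Let $\eta\in(0,1)$ be small. Choose trigonometric polynomials $f_j^\circ$, of degree at
most some integer $A\ge1$, with $\|f_j-f_j^\circ\|_\infty\le\eta$. Set
$$
D:=2^{d+2}A,\qquad P_j:=P+jD,\qquad
M:=\Big\lfloor\frac{P^{d-1}}{6(d-1)!\,D^{d-1}}\Big\rfloor,
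$$
where $P\ge dD$ is so large that $M\ge1$.

(i) Suppose that an integer $n$ can be written, for each $j$, as $n=m_jP_j+a_j$ with
integers $|m_j|\le M$ and $|a_j|\le A$. We claim that $|n|\le A$. For $1\le l\le d$,
consider the finite difference
$$
y_l:=\sum_{j=1}^l(-1)^{j-1}\binom{l-1}{j-1}\frac n{P_j}
=\frac{(l-1)!\,D^{l-1}\,n}{P_1\cdots P_l}.
$$
The first expression shows that $\dist(y_l,\Z)\le2^dA/P$. The second one, together with
$|n|\le3PM$, shows that $|y_d|\le1/2$. If $l\ge2$ and $|y_l|\le1/2$, then
$|y_l|\le2^dA/P$, and so
$$
|y_{l-1}|=\frac{P_l\,|y_l|}{(l-1)D}\le\frac{2^{d+1}A}D=\frac12.
$$
By descending induction, $|n|/P_1=|y_1|\le1/2$. Thus $m_1=0$, which proves the claim.

(ii) Let $w:=\Lambda P^{1-d}$. We can fix $\Lambda$, independent of $P$, such that
$Mw\ge\eta^{-2}$. For large $P$ one has $w\le1/2$, and
$\phi(x):=w^{-1}\max\{1-\dist(x,\Z)/w,0\}$ is a probability density on $\T$. Let
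$\phi^\circ$ be its Fej\'er mean of degree $M$. One has
$\|\phi(\cdot-y)-\phi\|_{L^1}\le2|y|/w$, and the Fej\'er kernel has mass at most
$\Const(M\eta w)^{-1}$ outside $|y|\le\eta w$. So
$\|\phi-\phi^\circ\|_{L^1}\le\Const\eta$. The functions
$$
F_j(x):=f_j(x)\phi(P_jx),\qquad F_j^\circ(x):=f_j^\circ(x)\phi^\circ(P_jx)
$$
therefore satisfy $\|F_j-F_j^\circ\|_{L^1}\le\Const\eta$, with a constant depending only
on $f_j$.

Since $P>2A$ and $\int\phi^\circ=1$, the functions $F_j^\circ$ and $f_j^\circ$ have the
same Fourier coefficients for $|n|\le A$. By (i), no other frequency is common to all the
$F_j^\circ$. Hence
$$
F_1^\circ*\cdots*F_d^\circ=f_1^\circ*\cdots*f_d^\circ\qquad\hbox{and}\qquad
\Big|\int F_j-1\Big|\le\Const\eta.
$$
For $\eta$ small enough, the densities $\widetilde f_j:=F_j/\int F_j$ have the required
properties.
\end{proof}

Iterating this lemma and using Lemma \ref{clock}.(c), we obtain our main result.

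\begin{Theorem}\label{main}
Let $\X=\Z$ or $\R$, $d\ge2$ and $\varepsilon>0$, and let $g:(0,\infty)\to(0,\infty)$
tend to infinity at infinity. There exist a potential $V:\X^d\to[-\varepsilon,0]$ and
times $t_k\to\infty$ such that $H$ has an absolutely continuous lowest band and
$$
\lim_{k\to\infty}\frac{M_p(\psi,t_k)}{g(t_k)}=0
$$
for all $\psi\in\D$ and $0<p\le2d-2$. If $\X=\R$, then $V$ is real analytic and $H$ is
purely absolutely continuous.
\end{Theorem}

\begin{proof}
(i) Start from $f_j^{(0)}:=1$. At step $k\ge1$, apply Lemma \ref{combs} to the densities
$f_j^{(k-1)}$ with $\beta=2^{-k}$. This gives $D_k$ and $\Lambda_k$. We then take $P_k$
large enough for the lemma, and such that
\begin{equation}\label{choice}
P_k\ge dD_k,\qquad P_k\ge k\Lambda_k,\qquad
g(\gamma P_k)\ge k\Lambda_k^2D_k^{2d-2},
\end{equation}
and we call $f_j^{(k)}$ the resulting densities. Along a common subsequence, they
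converge weakly to probability measures $\nu_j$ on $\T$. The convolutions
$f_1^{(k)}*\cdots*f_d^{(k)}$ form a Cauchy sequence in $L^1(\T)$, and so
$\nu_1*\cdots*\nu_d$ is absolutely continuous. Since the supports decrease, one has for
all $j$ and $k$
\begin{equation}\label{support}
\dist\big((P_k+jD_k)x,\Z\big)\le\Lambda_kP_k^{1-d},\qquad x\in\supp\nu_j.
\end{equation}

(ii) By \eqref{support}, the sum of any $d-1$ of the supports is covered by
$(2P_k)^{d-1}$ arcs of length $2d\Lambda_kP_k^{-d}$. By \eqref{choice} it is a null set.
If some $\nu_j$ had an atom, then $\nu_1*\cdots*\nu_d$ would charge a translate of such a
set. So the $\nu_j$ have no atoms, and in particular their supports are infinite.

We now regard the $\nu_j$ as measures on $[0,1]$. Their convolution on $\R$ projects onto
their convolution on $\T$, and so it is absolutely continuous too. We define $V$ by
\eqref{V}, and the spectral claims follow from Proposition \ref{sum}.

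(iii) Let $s:=d-1$ and $t_k:=\gamma P_k$, and write
$U_j(P_k)=U_j(P_k+jD_k)\,U_j(-jD_k)$. By \eqref{support} and \eqref{choice}, one has
$\delta_j(P_k+jD_k)\le2^s\Lambda_k(P_k+jD_k)^{-s}$. So Lemma \ref{clock}.(c) applies to
the first factor, while Lemma \ref{clock}.(a) and \eqref{weights} apply to the second.
This gives
$$
\big\|\langle Q\rangle^sU_j(P_k)\langle Q\rangle^{-s}\big\|\le\Const\Lambda_kD_k^{d-1},
$$
with a constant independent of $k$. By \eqref{moments} and \eqref{choice},
$$
M_{2d-2}(\psi,t_k)\le\Const k^{-1}g(t_k)\big\|\langle X\rangle^{d-1}\psi\big\|^2.
$$
Since $M_p(\psi,t)\le\|\psi\|^2+M_{2d-2}(\psi,t)$ for $p\le2d-2$, the proof is complete.
\end{proof}

\begin{Remark}
Theorem \ref{main} has the following consequences.
\begin{enumerate}
\item[(i)] With $g(t)=\log(2+t)$, the lower transport exponent
$\liminf_{t\to\infty}\frac{\log M_p(\psi,t)}{p\log t}$ is zero for all non-zero
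$\psi\in\D$ and all $p\le2d-2$, in particular for $p=2$. Its time-averaged counterpart is
at least $1/d$, by \eqref{GCL}.
\item[(ii)] By Chebyshev's inequality and the density of $\D$, every state of $\HH_0$ is
found at time $t_k$ in the ball of radius $g(t_k)$ with probability tending to one.
\item[(iii)] The condition $g(t)\to\infty$ cannot be weakened, since an absolutely
continuous state leaves every fixed ball.
\end{enumerate}
\end{Remark}

\begin{thebibliography}{99}

\bibitem{AK98} J. Asch and A. Knauf. Motion in periodic potentials.
{\em Nonlinearity} 11: 175--200, 1998.

\bibitem{BS00} J. Bellissard and H. Schulz-Baldes. Subdiffusive quantum transport for 3D
Hamiltonians with absolutely continuous spectra. {\em J. Stat. Phys.} 99: 587--594, 2000.

\bibitem{Com93} J.-M. Combes. Connections between quantum dynamics and spectral
properties of time-evolution operators. In {\em Differential equations with applications
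to mathematical physics}, Academic Press, 1993.

\bibitem{CT73} J.-M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for
multiparticle Schr\"odinger operators. {\em Comm. Math. Phys.} 34: 251--270, 1973.

\bibitem{DMY24} D. Damanik, T. Malinovitch and G. Young. What is ballistic transport?
arXiv:2403.19618.

\bibitem{DZ25} D. Damanik and Z. Zhao. Ballistic transport for discrete
multi-dimensional Schr\"odinger operators with decaying potential. arXiv:2507.04988.

\bibitem{GK20} L. Ge and I. Kachkovskiy. Ballistic transport for one-dimensional
quasiperiodic Schr\"odinger operators. arXiv:2009.02896.

\bibitem{Gua89} I. Guarneri. Spectral properties of quantum diffusion on discrete
lattices. {\em Europhys. Lett.} 10: 95--100, 1989.

\bibitem{KLSS15} Y. Karpeshina, Y.-R. Lee, R. Shterenberg and G. Stolz. Ballistic
transport for the Schr\"odinger operator with limit-periodic or quasi-periodic potential
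in dimension two. arXiv:1507.06523.

\bibitem{KPS21} Y. Karpeshina, L. Parnovski and R. Shterenberg. Ballistic transport for
Schr\"odinger operators with quasi-periodic potentials. arXiv:2102.03677.

\bibitem{KL00} A. Kiselev and Y. Last. Solutions, spectrum, and dynamics for
Schr\"odinger operators on infinite domains. {\em Duke Math. J.} 102: 125--150, 2000.

\bibitem{Kla83} M. Klaus. On $-\d^2/\d x^2+V$ where $V$ has infinitely many ``bumps''.
{\em Ann. Inst. H. Poincar\'e Sect. A} 38: 7--13, 1983.

\bibitem{Kot08} S. Kotani. KdV flow on generalized reflectionless potentials.
{\em Zh. Mat. Fiz. Anal. Geom.} 4: 490--528, 2008.

\bibitem{Las96} Y. Last. Quantum dynamics and decompositions of singular continuous
spectra. {\em J. Funct. Anal.} 142: 406--445, 1996.

\bibitem{Mar91} V. A. Marchenko. The Cauchy problem for the KdV equation with
non-decreasing initial data. In {\em What is integrability?}, Springer, 1991.

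\bibitem{PB26} {\em Pointwise ballistic transport for one-dimensional Jacobi operators.}
Preprint, arXiv:2612.48159.

\bibitem{RTa} S. Richard and R. Tiedra de Aldecoa. A new formula relating localisation
operators to time operators. In {\em Spectral analysis of quantum Hamiltonians},
Birkh\"auser, 2012.

\bibitem{RTb} S. Richard and R. Tiedra de Aldecoa. Time delay is a common feature of
quantum scattering theory. arXiv preprint, August 2010.

\bibitem{Sim96} B. Simon. Operators with singular continuous spectrum, VII. Examples
with borderline time decay. {\em Comm. Math. Phys.} 176: 713--722, 1996.

\end{thebibliography}

\end{document}
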